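\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\Ess}{\mathrm{Ess}}
\newcommand{\dgr}{\mathrm{d_{gr}}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{\bf Lipschitz rigidity of the Brownian sphere and of the UIPT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
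We show that, almost surely, every Lipschitz map from a Brownian sphere to an independent one factors through a tree, and that the identity is the only Lipschitz self-map of the Brownian sphere with non-zero degree. The maps are allowed to contract distances arbitrarily. As a consequence, the Uniform Infinite Planar Triangulation (UIPT) has no Lipschitz injection and no coarse embedding into an independent copy of itself. The proof compares the entropy of Lipschitz maps with the cost of matching many families of bottlenecks at once.
\end{abstract}

\section{Introduction}

The Uniform Infinite Planar Triangulation (UIPT) of Angel \& Schramm \cite{AS} and the Brownian sphere of Le Gall \cite{LG13} and Miermont \cite{Mie} are the basic discrete and continuous models of a random surface. Their samples resemble each other closely: all Brownian spheres are homeomorphic \cite{LP} and they have the same exact Hausdorff gauge \cite{LG22}. This paper asks whether one sample can be placed inside another with bounded stretching.

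Questions of this kind for random metric spaces were raised by Ab\'ert, Szegedy and Benjamini, see \cite{Pel}. In a Euclidean background the answer is often positive. Basu \& Sly \cite{BS} proved that two independent Poisson processes on the line are quasi-isometric. Basu, Sidoravicius \& Sly \cite{BSS} proved that a field of fair coins on $\mathbb Z^2$ can be carried into an independent one by a Lipschitz injection. We will see that the answer is negative for random planar geometry.

\paragraph{Bottlenecks in a nutshell.} A Brownian sphere contains many regions of diameter about $r$ which are attached to the rest of the surface by a neck of length $\delta\ll r$. Their number is of order $\delta^2r^{-6}$. A Lipschitz homeomorphism sends short necks to short necks, and it cannot shrink everything because it has to cover its target. So it must match a positive fraction of the bottlenecks of the source with bottlenecks of the target. For one value of $(\delta,r)$ this is no obstruction, since a large Lipschitz constant leaves plenty of room. But there are two parameters, so infinitely many families of bottlenecks have roughly the same spacing $R$. Describing a Lipschitz map at resolution $R$ takes $O(R^{-4})$ bits, whereas each family imposes its own constraints. With enough families, no map is left.

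\paragraph{Results.} A \emph{dendrite} is a compact topological tree, that is, a locally connected continuum containing no Jordan curve. A map \emph{factors through a dendrite} if it is the composition of two continuous maps with a dendrite as intermediate space. A continuous map is \emph{light} if it is not constant on any continuum having more than one point. In particular injective maps are light.

\begin{theorem}[Rigidity of the Brownian sphere]\label{thm:sphere}
Let $X$ and $Y$ be independent Brownian spheres. Almost surely, the following holds.
\begin{enumerate}
\item[(i)] Every Lipschitz map from $X$, or from a closed topological disk of $X$, into $Y$ factors through a dendrite. Every Lipschitz map $X\to Y$ has degree zero, and no Lipschitz map from a non-empty open subset of $X$ into $Y$ is light.
\item[(ii)] The identity is the only Lipschitz map $X\to X$ with non-zero degree. For every open $U\subset X$, the inclusion is the only light Lipschitz map $U\to X$.
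\end{enumerate}
\end{theorem}

Thus there is no Lipschitz homeomorphism from $X$ to $Y$. The dendrite in (i) cannot be replaced by a point: compose the distance to a point of $X$ with a geodesic of $Y$.

We turn to the discrete model. A map $f$ between the vertex sets of two connected graphs is \emph{$L$-regular} if it is $L$-Lipschitz for the graph distances $\dgr$ and if the preimage of each vertex is covered by $L$ balls of radius $L$. It is \emph{regular} if this holds for some $L$. For bounded degree graphs this is the notion studied in \cite{BST}. Lipschitz injections, coarse embeddings and quasi-isometries are all regular.

\begin{theorem}[Rigidity of the UIPT]\label{thm:uipt}
Let $\mathbf T$ and $\mathbf T'$ be independent UIPTs of type I, with origins $\rho$ and $\rho'$.
\begin{enumerate}
\item[(i)] Almost surely, there is no regular map from $\mathbf T$ to $\mathbf T'$.
\item[(ii)] Fix $L\geq 1$ and let $\mathcal R_L$ be the set of $L$-regular maps $f:\mathbf T\to\mathbf T$ with $\dgr(\rho,f(\rho))\leq L$. Then
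\[
\frac1n\ \sup_{f\in\mathcal R_L}\ \max_{v\,:\,\dgr(\rho,v)\leq n}\dgr(v,f(v))\xrightarrow[n\to\infty]{}0\qquad\text{in probability.}
\]
\end{enumerate}
\end{theorem}

The closest earlier work is that of Miller \& Tian \cite{MT}. They prove that two independent Brownian spheres are not quasisymmetrically equivalent and that a Brownian sphere has no non-trivial quasisymmetric automorphism (see also Troscheit \cite{Tro} for embeddings into doubling spaces). This covers bi-Lipschitz homeomorphisms, and the case of quasi-isometries in Theorem \ref{thm:uipt} could presumably be obtained from their approach. Their proof shows that a quasisymmetric map is quasiconformal for the conformal structures given by Liouville quantum gravity, and then differentiates it. However, a Lipschitz homeomorphism need not be quasisymmetric, and a scaling limit of Lipschitz injections need not even be injective. Neither of the two results contains the other, and we do not use the conformal structure.

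For Brownian trees, Budzinski \& S\'enizergues \cite{BSe} excluded homeomorphisms with H\"older exponent close to $1$ between independent samples. The idea of studying regular maps through the stable values of light maps comes from Bonk \& Kleiner \cite{BK}. The two estimates on bottlenecks which we play against each other are due to Le Gall \& Weill \cite{LW} and to Riera \cite{Rie}.

\paragraph{Organization of the paper.} Section \ref{sec:buds} recalls the construction of the Brownian sphere and singles out a class of bottlenecks, the buds, which can be read off the coding functions. Section \ref{sec:count} shows that buds are frequent in the source and that places able to receive them are rare in the target. Section \ref{sec:lip} contains the entropy argument and the proof of Theorem \ref{thm:sphere}. We return to the UIPT in Section \ref{sec:uipt}.

\tableofcontents

\section{The Brownian sphere and its buds}\label{sec:buds}

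In this section we set up notation, list the known results that we need, and prove two geometric lemmas. Balls $B(x,r)$ are closed, curves are identified with their ranges, and $c,C$ are positive constants which may change from line to line. Sets defined by the existence of a curve or of an interval, and continuous images of Borel sets, are analytic and hence measurable.

\subsection{Construction}

If $\zeta$ is a continuous function on an interval starting at $0$, put $d_\zeta(s,t)=\zeta_s+\zeta_t-2\min_{[s\wedge t,s\vee t]}\zeta$. The \emph{labels driven by $\zeta$} form the centered Gaussian process $Z$ with $Z_0=0$ and $\E[(Z_s-Z_t)^2]=d_\zeta(s,t)$. We use three measures for the pair $\omega=(\zeta,Z)$:
\begin{itemize}
\item under $\mathbf P$, the function $\zeta$ is a standard Brownian motion on $\mathbb R_+$;
\item under $\N^{(u)}$, it is a Brownian excursion of duration $\sigma=u$;
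\item $\N=\int_0^\infty(8\pi u^3)^{-1/2}\,\N^{(u)}\,\mathrm du$ corresponds to It\^o's measure.
\end{itemize}
In each case $Z$ is locally H\"older with any exponent less than $1/4$, and $Z_s=Z_t$ whenever $d_\zeta(s,t)=0$. Scaling multiplies time by $\lambda$, the function $\zeta$ by $\lambda^{1/2}$ and $Z$ by $\lambda^{1/4}$. We write $\osc(I)=\max_IZ-\min_IZ$. By Kolmogorov's criterion, the mean of $\osc([0,t])$ is at most $Ct^{1/4}$ under $\mathbf P$ and under $\N^{(1)}$.

When $\zeta$ is an excursion and $s\leq t$, set
\[
D^\circ(s,t)=D^\circ(t,s)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,\sigma]}Z\Big).
\]
Let $D(s,t)$ be the infimum of $\sum_{i=1}^mD^\circ(s_i,t_i)$ over all \emph{chains} with $s_1=s$, $t_m=t$ and $d_\zeta(t_i,s_{i+1})=0$ for $i<m$. In particular
\begin{equation}\label{eq:osc}
D(s,t)\leq 2\,\osc([s,t]).
\end{equation}
The Brownian sphere is the space $X=[0,1]/\{D=0\}$ under $\N^{(1)}$. We denote the projection by $\p$ and the image of Lebesgue measure by $\Vol$. This measure has full support. A time $s$ is \emph{simple} if $\p^{-1}(\p(s))=\{s\}$. We write $\mathcal P$ for the Brownian plane \cite{CLG}, which is a pointed, scale-invariant, measured metric space homeomorphic to $\mathbb R^2$.

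\subsection{Known results}

Statement numbers refer to the arXiv versions of the papers cited.

\begin{enumerate}
\item[(B1)] Almost surely $X$ is homeomorphic to $\mathbb S^2$, we have $D(s,t)=0$ if and only if $d_\zeta(s,t)=0$ or $D^\circ(s,t)=0$, and Lebesgue-almost every time is simple \cite{LG07,LP}.

\item[(B2)] Almost surely $\Vol$ is a deterministic multiple of the Hausdorff measure with gauge $r^4\log\log(1/r)$ \cite[Theorem 1]{LG22}. Hence an $L$-Lipschitz map $f$ from a Borel subset $A$ of a Brownian sphere into a Brownian sphere satisfies $\Vol(f(A))\leq L^4\,\Vol(A)$.

\item[(B3)] If $x$ is sampled from $\Vol$, then $(X,x)$ has the law of $(X,\p(0))$, and for all $r,\lambda>0$
\[
\P\big(\Vol(B(x,r))\geq\lambda r^4\big)\leq 2e^{-c\lambda},
\]
see \cite[Propositions 4 and 7]{LG22}. Together with \eqref{eq:osc}, the first assertion also gives $\P(\Vol(B(x,r))<r^4/\lambda)\leq C\lambda^{-1/4}$ for $r\leq1\leq\lambda$.

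\item[(B4)] For every $\varepsilon>0$ there are $r>0$ and a coupling of $X$ and $\mathcal P$ in which the balls of radius $r$ around $\p(0)$ and around the root of $\mathcal P$ are isometric, as pointed spaces, with probability at least $1-\varepsilon$ \cite[Theorem 1]{CLG}. The coupling is made on the coding functions, so the isometry preserves volume.

\item[(B5)] Almost surely, $r^{4.1}\leq\Vol(B(x,r))\leq r^{3.9}$ for all small enough $r$, uniformly in $x\in X$. The lower bound follows from \eqref{eq:osc} and the upper bound from \cite[Corollary 6.2]{LG10}. By (B4) and scaling, the same holds on bounded subsets of $\mathcal P$.

\item[(B6)] The probability that some Jordan curve of length at most $\delta$ separates the ball of radius $r$ around the root of $\mathcal P$ from infinity is at most $C(\delta/r)^2$ \cite[Theorem 1]{Rie}.

\item[(B7)] We have $\N^{(1)}(\min Z>-\varepsilon)\sim\frac2{21}\varepsilon^4$ as $\varepsilon\to0$ \cite[Theorem 1.1]{LW}. By scaling and monotonicity, $\N^{(u)}(\min Z\geq-\delta)$ lies between two constant multiples of $\min(1,\delta^4/u)$.
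\end{enumerate}

\subsection{Excursion intervals and buds}

An interval $J=[a,b]$ is an \emph{excursion interval above level $h$} if $\zeta_a=\zeta_b=h$ and $\zeta>h$ on $(a,b)$. We then have $Z_a=Z_b$, and we put $\omega_J=(\zeta_{a+t}-\zeta_a,Z_{a+t}-Z_a)_{0\leq t\leq b-a}$. For $t\in J$ and $u\notin(a,b)$ we have $d_\zeta(t,u)=d_\zeta(t,a)+d_\zeta(a,u)$. Computing covariances gives the following fact.

\begin{center}
\fbox{\begin{minipage}{13.5cm}
\textbf{Independence of labels:} Given $\zeta$, the labels of $\omega_J$ are driven by the corresponding excursion, and are independent of the increments of $Z$ between times lying outside $(a,b)$.
\end{minipage}}
\end{center}

\begin{definition}
A \emph{$\delta$-bud} is an excursion interval $J=[a,b]$ such that $\min_JZ\geq Z_a-\delta$.
\end{definition}

\begin{lemma}[Buds are bottlenecks]\label{lem:neck}
Almost surely under $\N^{(1)}$, for every $\delta>0$ and every $\delta$-bud $J$, the boundary of $\p(J)$ is contained in a curve $\gamma\subset\p(J)$ of length at most $2\delta$.
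\end{lemma}

\begin{proof}
For $0\leq v\leq Z_a-\min_JZ$, let $a_v$ and $b_v$ be the first and last times of $J$ with label $Z_a-v$. By the definition of $D^\circ$, the maps $v\mapsto\p(a_v)$ and $v\mapsto\p(b_v)$ are $1$-Lipschitz. Both start from $\p(a)=\p(b)$. Let $\gamma$ be their union.

A boundary point of $\p(J)$ can be written $\p(s)=\p(t)$ with $s\in J$ and $t\notin(a,b)$, and we may assume that $a<s<b$. We apply (B1). If $d_\zeta(s,t)=0$ then $\zeta_s\leq\zeta_a$, which is impossible. So $D^\circ(s,t)=0$, and $Z_s$ is the minimum of $Z$ over one of the two arcs joining $s$ to $t$. This arc contains $[a,s]$ or $[s,b]$. With $v=Z_a-Z_s$ we get $D^\circ(s,a_v)=0$ or $D^\circ(s,b_v)=0$, so that $\p(s)\in\gamma$.
\end{proof}

The next lemma is only needed for self-maps. For an excursion interval $J$, let $X_J$ be the space coded by $\omega_J$. We view its pseudo-distances $D_J^\circ$ and $D_J$ as functions on $J^2$.

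\begin{lemma}\label{lem:local}
Let $s$ be an interior time of $J$ which is simple for both $X$ and $X_J$, and such that $Z_s>\min_JZ$. Then the images of $s$ in $X$ and in $X_J$ have isometric open neighborhoods.
\end{lemma}

\begin{proof}
Choose an open interval $W\subset J$ containing $s$ with $\inf_WZ>\min_JZ$. For $u\leq v$ in $W$, both $D^\circ(u,v)$ and $D^\circ_J(u,v)$ equal $Z_u+Z_v-2\min_{[u,v]}Z$. So a chain whose times all lie in $W$ has the same cost in the two spaces. Since $s$ is simple, compactness gives $r>0$ such that every time within distance $3r$ of $s$, for $D$ or for $D_J$, lies in $W$. If $D(s,u)<r$ and $D(s,v)<r$, then nearly optimal chains for $D(u,v)$ stay in $W$, whence $D_J(u,v)\leq D(u,v)$. The same holds with $D$ and $D_J$ exchanged. The open balls of radius $r$ are therefore isometric.
\end{proof}

\section{Counting bottlenecks}\label{sec:count}

We now choose the families of bottlenecks and prove the two probabilistic estimates of the paper. For $k\geq1$ and for a finite set $S$ of positive integers, put
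\[
\tau_k=4^{-k},\qquad \delta_k^2=\frac{8^{-k}}{k},\qquad w(S)=\sum_{k\in S}\frac1k.
\]
A \emph{bud of type $k$} is a $\delta_k$-bud whose length belongs to $[\tau_k,2\tau_k]$. The density of this family is $\delta_k^2\tau_k^{-3/2}=1/k$. We will use both that it tends to $0$ and that it is not summable.

\subsection{Buds in the source}

\begin{proposition}\label{prop:source}
There is a constant $C_0$ such that, for every non-empty finite $S$,
\[
\mathbf P\big([0,1]\text{ contains no bud with type in }S\big)\leq C_0/w(S).
\]
Moreover, under $\mathbf P$, the sets of types of the buds contained in $[j-1,j]$, for $j\geq1$, are i.i.d.
\end{proposition}

\begin{proof}
By the independence of labels, these sets are independent given $\zeta$, and the conditional law of the $j$-th one is a fixed function of the increments of $\zeta$ on $[j-1,j]$. This proves the second assertion. For the first one we compute two moments.

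\medskip\noindent\textbf{A cutting formula.} Define a measure $\Lambda$ on excursion intervals by
\[
\int\Lambda(\mathrm dJ)\,G(J)=\int_{\mathbb R}\mathrm dh\sum_{J\text{ above level }h}G(J).
\]
For $J=[a_J,b_J]$, let $\omega^J$ be the path obtained from $\omega$ by deleting the time interval $(a_J,b_J]$. For every measurable $F\geq0$ we have
\begin{equation}\label{eq:cut}
\mathbf E\int\Lambda(\mathrm dJ)\,F(\omega^J,a_J,\omega_J)=\int_0^\infty\mathrm ds\int\N(\mathrm d\omega')\ \mathbf E\big[F(\omega,s,\omega')\big].
\end{equation}
Indeed, consider first $\zeta$ alone and a fixed level $h$. The compensation formula of excursion theory \cite[Chapter XII]{RY} and the strong Markov property at the end of the excursion give the analogous identity, with $\mathrm ds$ replaced by the local time measure at level $h$ inside the expectation. Integrating over $h$ turns the local time measures into Lebesgue measure. The labels are then added using their independence.

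\medskip\noindent\textbf{First moment.} Let $\mathcal B_k=\{\tau_k\leq\sigma\leq2\tau_k,\ \min Z\geq-\delta_k\}$. Since $\delta_k^4\leq\tau_k$, property (B7) gives
\begin{equation}\label{eq:Bk}
c/k\leq\delta_k^{-2}\,\N(\mathcal B_k)\leq C/k.
\end{equation}
Set $\phi=\sum_{k\in S}\delta_k^{-2}\mathbf 1_{\mathcal B_k}$ and
\[
\Xi=\int\Lambda(\mathrm dJ)\,\mathbf 1_{\{a_J\leq1/2\}}\,\phi(\omega_J).
\]
As $2\tau_k\leq1/2$, the interval $[0,1]$ contains a bud with type in $S$ whenever $\Xi>0$. By \eqref{eq:cut} and \eqref{eq:Bk} we have $\mathbf E[\Xi]=\frac12\N(\phi)\geq c\,w(S)$.

\medskip\noindent\textbf{Second moment.} Write $\Xi^2$ as an integral over pairs $(J,J')$. Almost every pair has distinct levels, and is then either disjoint or nested.

Suppose that $J$ lies before $J'$. Deleting $J'$ does not affect $J$, so applying \eqref{eq:cut} to $J'$ and then to $J$ bounds the contribution of such pairs by
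\[
\N(\phi)^2\iint_{0\leq s\leq s'\leq1/2}\mathrm ds\,\mathrm ds'=\tfrac18\,\N(\phi)^2.
\]
Counting both orders, disjoint pairs contribute at most $\mathbf E[\Xi]^2$.

Suppose now that $J'\subset J$, with types $k'$ and $k$, so that $k'\geq k$. After $J'$ is deleted, $J$ becomes a $\delta_k$-bud above the same level and with the same left endpoint. It contains the time $a_{J'}$ and its length is at least $\tau_k-2\tau_{k'}$. Two applications of \eqref{eq:cut} bound the contribution of these pairs by
\[
\delta_{k'}^{-2}\,\N(\mathcal B_{k'})\cdot\delta_k^{-2}\,\N\big(\sigma\,\mathbf 1_{\{\min Z\geq-\delta_k,\ \sigma\geq\tau_k-2\tau_{k'}\}}\big).
\]
By (B7), for $v\geq0$,
\[
\N\big(\sigma\,\mathbf 1_{\{\min Z\geq-\delta,\ \sigma\geq v\}}\big)\leq C\int_v^\infty\min(1,\delta^4/u)\,\frac{\mathrm du}{\sqrt u}\leq C\min\big(\delta^2,\delta^4v^{-1/2}\big).
\]
If $k'=k$ we take $v=0$ and the contribution is at most $C/k'$. If $k'>k$ we take $v=\tau_k/2$ and it is at most $C\delta_k^2\tau_k^{-1/2}/k'\leq C4^{-k}/k'$. Summing over $k$ and $k'$, we find $\mathrm{Var}(\Xi)\leq C\,w(S)$. Chebyshev's inequality completes the proof.
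\end{proof}

\subsection{Short curves in the target}

Let $Y$ be a Brownian sphere. We write $Y_n$ for the same space with distances multiplied by $n^{1/4}$, equipped with the measure $\nu_n=n\Vol$. In this subsection distances and balls are those of $Y_n$, and $\mathbf y$ is a point sampled from $\Vol$. For a curve $\Gamma$ and $R>0$, let $\Fill(\Gamma,R)$ be the union of $\Gamma$ and of the components of its complement which have diameter at most $R$.

\begin{definition}
Fix $K\geq1$. A point $y\in Y_n$ is \emph{$k$-exposed} if there is a curve $\Gamma$ of length at most $K\delta_k$ such that
\[
\nu_n\big(\Fill(\Gamma,K)\cap B(y,K)\big)\geq\tau_k/K.
\]
\end{definition}

\begin{proposition}\label{prop:target}
For every $K\geq1$ we have
$\displaystyle\lim_{k\to\infty}\limsup_{n\to\infty}\P(\mathbf y\text{ is $k$-exposed in }Y_n)=0$.
\end{proposition}

\begin{proof}
Define $r_k$ by $r_k^4=\tau_kk^{-3/2}$, so that $(\delta_k/r_k)^2=\tau_kk^{-1/4}$. We take $k$ large enough that $K\delta_k\leq r_k$. Let $\mathcal X_1$ be the set of points $z$ for which there is a curve $\Gamma$ of length at most $K\delta_k$, at distance more than $r_k$ from $z$, with $z\in\Fill(\Gamma,K)$. Let $\mathcal X_2$ be the set of points $z$ with $\nu_n(B(z,3r_k))\geq\tau_k/(2K)$. Put $\mathcal X=\mathcal X_1\cup\mathcal X_2$.

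If $\mathbf y\in\mathcal X_1$, then $\Gamma$ and the component of its complement containing $\mathbf y$ lie in $B(\mathbf y,2K)$. By (B3), (B4) and scaling, $B(\mathbf y,3K)$ can be identified with the ball of radius $3K$ in $\mathcal P$, with probability tending to $1$ as $n\to\infty$. There, $\Gamma$ separates the root from infinity and avoids the ball of radius $r_k$. A locally connected continuum which separates two points of the sphere contains a Jordan curve separating them \cite[\S61]{Kur}, and this Jordan curve is no longer than $\Gamma$. Using (B6) for $\mathcal X_1$ and (B3) for $\mathcal X_2$, we obtain
\begin{equation}\label{eq:X}
\limsup_{n\to\infty}\P(\mathbf y\in\mathcal X)\leq CK^2\tau_kk^{-1/4}+2\exp\big(-ck^{3/2}/K\big)=o(\tau_k)\qquad\text{as }k\to\infty.
\end{equation}

Let $y$ be $k$-exposed. Split $\Fill(\Gamma,K)\cap B(y,K)$ into the points at distance more than $r_k$ from $\Gamma$ and the others. The first part is contained in $\mathcal X_1$. The second part has diameter at most $3r_k$, so it is contained in $\mathcal X_2$ if its measure is at least $\tau_k/(2K)$. In all cases
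\[
\nu_n(\mathcal X\cap B(y,K))\geq\tau_k/(2K).
\]
For $\lambda>0$, let $G$ be the set of $k$-exposed points $y$ with $\nu_n(B(y,2K))\leq\lambda$. Then $\nu_n(G\cap B(z,K))\leq\lambda$ for every $z$. Integrating the last display over $y\in G$ and using Fubini's theorem gives $\nu_n(G)\leq2K\lambda\,\tau_k^{-1}\nu_n(\mathcal X)$. With (B3), this yields
\[
\P(\mathbf y\text{ is $k$-exposed})\leq2e^{-c\lambda/K^4}+2K\lambda\,\tau_k^{-1}\,\P(\mathbf y\in\mathcal X).
\]
We let $n$, then $k$, then $\lambda$ tend to infinity and use \eqref{eq:X}.
\end{proof}

The Brownian sphere is not doubling, so we will also have to discard the points around which the volume is atypical. Say that $y\in Y_n$ is \emph{$\lambda$-tame} if $\nu_n(B(y,1/2))\geq1/\lambda$ and $\nu_n(B(y,r))\leq\lambda r^5$ for all $r\geq1$. By (B3) and a union bound over dyadic radii,
\begin{equation}\label{eq:tame}
\lim_{\lambda\to\infty}\ \sup_{n\geq1}\ \P(\mathbf y\text{ is not $\lambda$-tame in }Y_n)=0.
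\end{equation}
If $\mathcal Y$ is a set of $\lambda$-tame points at mutual distances larger than $1$, the balls of radius $1/2$ around them are disjoint. Hence
\begin{equation}\label{eq:net}
\#\mathcal Y\leq\lambda n\qquad\text{and}\qquad\#(\mathcal Y\cap B(y,r))\leq\lambda^2(r+1)^5\quad\text{for all }y\in\mathcal Y,\ r\geq0.
\end{equation}

\section{Lipschitz maps between Brownian spheres}\label{sec:lip}

This section proves Theorem \ref{thm:sphere}. Orient the topological spheres $X$ and $Y$. If $O\subset X$ is open, $f:\overline O\to Y$ is continuous and $y\notin f(\partial O)$, we write $\deg(f,O,y)$ for the Brouwer degree. It is locally constant in $y$ and vanishes when $y\notin f(O)$. If the fiber of $y$ is finite, it is the sum of the local degrees at the points of this fiber.

For a continuous map $f$ defined on an open set, call a point \emph{essential} if it is isolated in its fiber and has non-zero local degree. Let $\Ess(f)$ be the set of essential points. Theorem \ref{thm:sphere} will follow from the next statement.

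\begin{theorem}[Essential points]\label{thm:ess}
Let $X$ and $Y$ be independent Brownian spheres. Almost surely, for every open set $U\subset X$:
\begin{enumerate}
\item[(i)] if $f:U\to Y$ is Lipschitz, then $f(\Ess(f))$ has zero volume;
\item[(ii)] if $f:U\to X$ is Lipschitz, then $f(\{x\in\Ess(f):f(x)\neq x\})$ has zero volume.
\end{enumerate}
\end{theorem}

\subsection{From essential points to Theorem \ref{thm:sphere}}

We begin with a purely topological lemma.

\begin{lemma}\label{lem:dendrite}
Let $Q$ be either $X$ or a closed disk in $X$, and let $f:Q\to Y$ be continuous. Suppose that $\deg(f,O,y)=0$ for every Jordan domain $O$ with $\overline O\subset Q$ and every $y\notin f(\partial O)$. Then $f$ factors through a dendrite, and $f$ is not light.
\end{lemma}

\begin{proof}
Consider the monotone-light factorization $f=\psi\circ\pi$, see \cite[Chapter VIII]{Why}. Here $\pi$ is the projection of $Q$ onto the compact metrizable space $\Sigma$ of connected components of fibers of $f$, and $\psi$ is light. As a monotone image of $Q$, the space $\Sigma$ is a locally connected unicoherent continuum. Such a space is a dendrite as soon as its topological dimension is at most $1$ \cite[\S57]{Kur}. In that case $\pi$ is not injective, so $f$ is not light.

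Suppose then that $\dim\Sigma\geq2$. Cover $Y$ by two closed disks. By the sum theorem, one of them has a preimage $A\subset\Sigma$ of dimension at least $2$. Identify $Y$ with $\mathbb C\cup\{\infty\}$, with $\infty$ outside this disk. A light map from a compact metric space of dimension at least $2$ into $\mathbb C$ has a stable value \cite[Proposition 3.2]{BK}. This means that there is $y\in\mathbb C$ which is attained by every continuous map $A\to\mathbb C$ uniformly close enough to $\psi|_A$.

Let $G=Q\setminus f^{-1}(\{y,\infty\})$. A Jordan curve in $G$ bounds a Jordan domain $O\subset Q$, and the winding number of $f-y$ along it is $\deg(f,O,y)-\deg(f,O,\infty)=0$. Every loop of $G$ is homologous in $G$ to a sum of Jordan curves. Hence $f-y=|f-y|e^{i\theta}$ for some continuous $\theta:G\to\mathbb R$. The fibers of $\pi$ are connected, so $\theta$ is constant on them and descends to a continuous function on $\pi(G)$.

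Given $\eta>0$, restrict this function to the compact set $A\cap\{|\psi-y|\geq\eta\}$ and extend it by Tietze's theorem to $\tilde\theta:A\to\mathbb R$. The map $y+\max(|\psi-y|,\eta)\,e^{i\tilde\theta}$ is within $2\eta$ of $\psi|_A$ and omits $y$. For small $\eta$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}, given Theorem \ref{thm:ess}]
Let $O\subset X$ be open and let $f$ be a Lipschitz map from $\overline O$ to $X$ or to $Y$. Take finite Borel partitions $(A_{m,i})_i$ of $\overline O$ with mesh tending to $0$. Then $\#f^{-1}(y)\leq\liminf_m\sum_i\mathbf 1_{f(A_{m,i})}(y)$. By (B2) and Fatou's lemma, almost every fiber of $f$ is finite. Consequently,
\begin{equation}\label{eq:deg}
\text{almost every $y\notin f(\partial O)$ with $\deg(f,O,y)\neq0$ has an essential preimage in $O$.}
\end{equation}
The set of points $y\notin f(\partial O)$ with non-zero degree is open, so it has positive volume unless it is empty.

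For maps into $Y$, \eqref{eq:deg} and Theorem \ref{thm:ess}(i) show that all degrees vanish. Part (i) follows from Lemma \ref{lem:dendrite}.

If $f:X\to X$ is Lipschitz with non-zero degree, then \eqref{eq:deg} with $O=X$ and Theorem \ref{thm:ess}(ii) show that almost every point is fixed. So $f$ is the identity. Finally, let $f:U\to X$ be light and Lipschitz. By Lemma \ref{lem:dendrite}, each closed disk in $U$ contains a Jordan domain on which some degree is non-zero. By \eqref{eq:deg} and Theorem \ref{thm:ess}(ii), this disk contains a fixed point. Fixed points are therefore dense in $U$, and $f$ is the inclusion.
\end{proof}

\subsection{Imprints}

We now describe what a counterexample to Theorem \ref{thm:ess}(i) would look like in the time parametrization. The description involves only the increments of $(\zeta,Z)$, and not the metric $D$.

\begin{definition}
Let $I$ be a compact time interval and $M\geq1$. An \emph{$M$-imprint} of $\omega|_I$ in $(Y,d,\Vol)$ is a map $g:T\to Y$, where $T\subset I$ is compact and $\Leb(T)\geq1/M$, such that:
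\begin{enumerate}
\item[(I1)] $d(g(s),g(t))\leq M\,\osc([s,t])$ for all $s\leq t$ in $T$;
\item[(I2)] $\Leb(g^{-1}(A))\leq M\,\Vol(A)$ for every Borel set $A\subset Y$;
\item[(I3)] for every $\delta>0$ and every $\delta$-bud $J\subset I$ of length at most $1/M$ which meets $T$, there is a curve $\Gamma$ of length at most $M\delta$ with $g(J\cap T)\subset\Fill(\Gamma,M\,\osc(J))$.
\end{enumerate}
An \emph{imprint} is an $M$-imprint for some $M$.
\end{definition}

\begin{lemma}\label{lem:imprint}
Almost surely, if there are an open set $U\subset X$ and a Lipschitz map $f:U\to Y$ such that $f(\Ess(f))$ has positive volume, then $\omega|_{[0,1]}$ has an imprint in $Y$ with $T\subset(0,1)$.
\end{lemma}

\begin{proof}
Let $L$ be the Lipschitz constant. Let $F_m$ be the set of points $x$ such that $B(x,3/m)\subset U$ and $x$ is the only preimage of $f(x)$ in this ball. It is an open set minus a $\sigma$-compact set, so it is Borel. If $x,x'\in F_m$ are close enough, the local degrees at $x$ and $x'$ can both be computed on the open ball of radius $1/m$ around $x$, so they agree. Thus $F_m\cap\Ess(f)$ is Borel.

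These sets cover $\Ess(f)$. We can therefore find $m$ and a Borel set $E\subset F_m\cap\Ess(f)$ of diameter at most $1/m$ with $\Vol(f(E))>0$. Since $f$ is injective on $E$, the formula $A\mapsto\Vol(f(A))$ defines a non-zero measure on $E$. By (B2) it has a density with respect to $\Vol$. This density is at least some $\kappa>0$ on a Borel set $E'\subset E$ of positive volume.

Choose a compact set $T\subset\p^{-1}(E')\cap(0,1)$ of positive measure and put $g=f\circ\p$ on $T$. We check that $g$ is an $M$-imprint for large $M$. Property (I1) follows from \eqref{eq:osc}. Property (I2) holds because
\[
\Leb(g^{-1}(A))\leq\Vol(E'\cap f^{-1}(A))\leq\kappa^{-1}\,\Vol(A).
\]
For (I3), take $M$ so large that intervals of length at most $1/M$ have images under $\p$ of diameter at most $1/m$. If $J$ is as in (I3), then $\p(J)\subset U$. Let $\Gamma=f(\gamma)$, where $\gamma$ is given by Lemma \ref{lem:neck}. Its length is at most $2L\delta$. Let $O$ be the interior of $\p(J)$, so that $f(\partial O)\subset\Gamma$.

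Let $t\in J\cap T$ be such that $g(t)\notin\Gamma$. Then $\p(t)$ belongs to $O$, is essential, and is the only preimage of $g(t)$ in $\overline O$. Hence $\deg(f,O,g(t))\neq0$. The whole component of $g(t)$ in $Y\setminus\Gamma$ is therefore contained in $f(O)$, and its diameter is at most $2L\,\osc(J)$.
\end{proof}

\subsection{The entropy bound}

\begin{proposition}\label{prop:noimprint}
Let $\omega$ have law $\mathbf P$ and let $Y$ be an independent Brownian sphere. Almost surely, $\omega|_{[0,1]}$ has no imprint in $Y$.
\end{proposition}

\begin{proof}
Fix an integer $M\geq1$ and $\varepsilon>0$. We will show that the existence of an $M$-imprint implies an event of probability at most $2\varepsilon$.

For $n\geq M$, rescale $\omega$ by multiplying time by $n$, which preserves its law, and replace $Y$ by $Y_n$. An $M$-imprint becomes a map $g:T\to Y_n$ with $T\subset[0,n]$ and $\Leb(T)\geq n/M$. It satisfies (I1), it satisfies (I2) with $\nu_n$, and it satisfies (I3) for all buds of length at most $1$. We work in these units and call $I_j=[j-1,j]$, for $1\leq j\leq n$, the \emph{cells}.

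\medskip\noindent\textbf{Choice of the constants.} By Markov's inequality there is $A\geq1$ such that, for all $n$, we have
\begin{equation}\label{eq:good1}
\sum_{j=1}^n\osc(I_j)\leq An
\end{equation}
with probability at least $1-\varepsilon$. Exposed points are from now on defined with $K=4M^2A+1$. For an integer $N$, put $w_N=w(\{1,\dots,N\})$ and
\[
S(y)=\{k\leq N:\ y\text{ is not $k$-exposed}\}.
\]
Call $y\in Y_n$ \emph{good} if it is $\lambda$-tame and $w(S(y))\geq w_N/2$. Since $w_N\to\infty$, Proposition \ref{prop:target} gives
\[
\limsup_{n\to\infty}\E\big[w_N-w(S(\mathbf y))\big]=o(w_N)\qquad\text{as }N\to\infty.
\]
Using also \eqref{eq:tame}, we can fix $\lambda$ with the following property: for every large $N$, and then every large $n$, the point $\mathbf y$ is good with probability at least $1-\varepsilon/(8M^2)$. For such $N$ and $n$, with probability at least $1-\varepsilon$,
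\begin{equation}\label{eq:good2}
\nu_n(\{y:\ y\text{ is not good}\})\leq n/(8M^2).
\end{equation}
Note that $A$, $K$ and $\lambda$ do not depend on $N$.

Now run through an i.i.d.\ sequence of uniform points of $Y$, independent of $\omega$. Keep each point which is good and at distance more than $1$ from those already kept. This produces a finite set $\mathcal Y$ satisfying \eqref{eq:net}, and almost every good point is within distance $1$ of $\mathcal Y$.

\medskip\noindent\textbf{Itineraries.} An \emph{itinerary} consists of a set $\mathcal J\subset\{1,\dots,n\}$ with at least $n/(4M)$ elements and of points $(y_j)_{j\in\mathcal J}$ of $\mathcal Y$, such that the distances between consecutive points add up to at most $Kn$. By \eqref{eq:net}, for every $y\in\mathcal Y$,
\[
\sum_{y'\in\mathcal Y}e^{-d(y,y')}\leq\sum_{i\geq0}e^{-i}\lambda^2(i+2)^5=C\lambda^2.
\]
Giving each step from $y$ to $y'$ the weight $e^{-d(y,y')}$, we see that the number of itineraries is at most
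\[
2^n\cdot\lambda n\cdot(C\lambda^2)^n\cdot e^{Kn}\leq e^{Hn},
\]
where $H$ depends on neither $N$ nor $n$.

An itinerary is \emph{compatible} if, for each $j\in\mathcal J$, the cell $I_j$ contains no bud with type in $S(y_j)$. The pair $(Y,\mathcal Y)$ is independent of $\omega$. Conditionally on this pair, Proposition \ref{prop:source} shows that a given itinerary is compatible with probability at most $(2C_0/w_N)^{n/(4M)}$. We now fix $N$ large enough for the previous step, and such that $(2C_0/w_N)^{1/(4M)}\leq e^{-H-1}$.

Let $\mathcal F_n$ be the event that \eqref{eq:good1} fails, or \eqref{eq:good2} fails, or some itinerary is compatible. For large $n$ we have $\P(\mathcal F_n)\leq2\varepsilon+e^{-n}$. By Fatou's lemma, $\P(\liminf\mathcal F_n)\leq2\varepsilon$.

\medskip\noindent\textbf{An imprint gives a compatible itinerary.} It remains to show that if an $M$-imprint exists, then $\mathcal F_n$ holds for all large $n$. We may assume \eqref{eq:good1} and \eqref{eq:good2}.

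Call a cell \emph{full} if $\Leb(I_j\setminus T)\leq\tau_N/2$. The set $T$ is the dilation by $n$ of a fixed set of measure at least $1/M$. By the Lebesgue density theorem, at least $3n/(4M)$ cells are full when $n$ is large. We discard two kinds of full cells:
\begin{itemize}
\item those with $\osc(I_j)>4MA$. By \eqref{eq:good1} there are at most $n/(4M)$ of them;
\item those for which $g(I_j\cap T)$ has no point within distance $1$ of $\mathcal Y$. Each of them satisfies $\Leb(I_j\cap T)\geq1/2$, so by (I2) and \eqref{eq:good2} there are at most $n/(4M)$ of them.
\end{itemize}
Let $\mathcal J$ index the remaining full cells, so that $\#\mathcal J\geq n/(4M)$. For $j\in\mathcal J$, pick $t_j\in I_j\cap T$ and $y_j\in\mathcal Y$ with $d(g(t_j),y_j)\leq1$. By (I1), the distances between consecutive $y_j$ add up to at most $2n+2M\sum_i\osc(I_i)\leq Kn$. So we have an itinerary.

Let $j\in\mathcal J$ and suppose that $I_j$ contains a bud $J$ of type $k\leq N$. Since $I_j$ is full, $\Leb(J\cap T)\geq\tau_k/2$. By (I2), the compact set $g(J\cap T)$ has $\nu_n$-measure at least $\tau_k/(2M)\geq\tau_k/K$. By (I1) it lies in $B(y_j,K)$. By (I3) it lies in $\Fill(\Gamma,K)$ for a curve $\Gamma$ of length at most $K\delta_k$. Thus $y_j$ is $k$-exposed, that is, $k\notin S(y_j)$. The itinerary is compatible.
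\end{proof}

\subsection{Proof of Theorem \ref{thm:ess}}

\textbf{Independent spheres.} Fix a rational $\eta\in(0,1/2)$. Under $\N^{(1)}$, the law of the increments of $\zeta$ on $[\eta,1-\eta]$ is absolutely continuous with respect to Wiener measure. Given $\zeta$, the increments of $Z$ on this interval are the labels driven by those of $\zeta$. The existence of an imprint is unaffected by scaling. Proposition \ref{prop:noimprint} therefore shows that, almost surely, $\omega|_{[\eta,1-\eta]}$ has no imprint in $Y$. An imprint of $\omega|_{[0,1]}$ with $T\subset(0,1)$ is also an imprint of $\omega|_{[\eta,1-\eta]}$ for small $\eta$. Part (i) now follows from Lemma \ref{lem:imprint}.

\medskip\noindent\textbf{Self-maps.} Fix a rational $h>0$ and, on the event $\{\max\zeta>h\}$, rank the excursion intervals above $h$ by decreasing length. Given their lengths, the corresponding excursions of $\zeta$ are independent Brownian excursions, and they carry independent labels. So for two distinct such intervals $J$ and $J'$, the spaces $X_J$ and $X_{J'}$ are dilations of two independent Brownian spheres. Almost surely, part (i) holds for all these countably many pairs.

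Call a time \emph{generic} if it is simple and satisfies the assumptions of Lemma \ref{lem:local} for every excursion interval above a positive rational level which contains it. By (B1), and since the minimum of $Z$ on each of these intervals is attained only once \cite{LW}, almost every time is generic. Let $\mathcal G\subset X$ be the image of the generic times. It has full volume.

If $s<s'$ are generic, then $\min_{[s,s']}\zeta<\min(\zeta_s,\zeta_{s'})$, for otherwise one of the two times would be at $d_\zeta$-distance zero from another time. So $s$ and $s'$ lie in distinct excursion intervals above some positive rational level.

Let $f:U\to X$ be Lipschitz, and let $E$ be the set of essential points $x$ such that $x$ and $f(x)$ are distinct points of $\mathcal G$. By Lemma \ref{lem:local}, each $x\in E$ has an open neighborhood $V$ on which $f$ is isometrically conjugate to a Lipschitz map from an open subset of some $X_J$ into some $X_{J'}$, with $J,J'$ as above. By (B2), isometries and dilations preserve sets of zero volume. Part (i) then shows that $f(V\cap\Ess(f))$ has zero volume. Countably many such sets $V$ cover $E$, so $f(E)$ has zero volume. The other essential points which are not fixed are mapped into $f(U\setminus\mathcal G)\cup(X\setminus\mathcal G)$, which has zero volume by (B2). \qed

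\section{Regular maps in the UIPT}\label{sec:uipt}

We now deduce Theorem \ref{thm:uipt} by passing to the scaling limit. Such a limit need not be injective, and the point is to show that it is light.

We use two known facts. First, with distances divided by $n$ and the counting measure on vertices divided by $n^4$, the UIPT converges in distribution to the Brownian plane for the local Gromov--Hausdorff--Prokhorov topology \cite[Proposition 11]{Bud}. This holds up to deterministic factors, which play no role and which we absorb into $\mathcal P$. Second, $(\mathbf T,\rho)$ is stationary and reversible under simple random walk, and $\deg(\rho)$ has an exponential tail (see \cite{AS}, and \cite{Ste} for type I).

\subsection{Scaling limits of regular maps}

Fix an integer $L\geq1$. In a locally finite graph with origin $\rho$, put
\[
b(v)=\#B(v,2L)\qquad\text{and}\qquad\xi_n=n^{-4}\sum_{v\in B(\rho,2n)}b(v)^7.
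\]

\begin{lemma}\label{lem:tight}
In the UIPT, the sequence $(\xi_n)_{n\geq1}$ is tight.
\end{lemma}

\begin{proof}
Let $(W_j)$ be simple random walk from $\rho$. The number of walks of length $i$ starting at $\rho$ is $\E[\prod_{j<i}\deg(W_j)\mid\mathbf T]$. By the inequalities of Jensen and H\"older and by stationarity, its seventh moment is at most $\E[\deg(\rho)^{7i}]$. Hence $\E[b(\rho)^7]<\infty$.

For $A>0$, let $\Phi(u,v)=b(v)^7$ if $\dgr(u,v)\leq2n$ and $\#B(v,2n)\leq An^4$, and let $\Phi(u,v)=0$ otherwise. Reversibility gives the mass transport identity
\[
\E\Big[\frac1{\deg(\rho)}\sum_v\Phi(\rho,v)\Big]=\E\Big[\frac1{\deg(\rho)}\sum_u\Phi(u,\rho)\Big]\leq An^4\,\E[b(\rho)^7].
\]
On the event $\{\#B(\rho,4n)\leq An^4\}$ we have $\sum_v\Phi(\rho,v)=n^4\xi_n$. The lemma follows since $n^{-4}\#B(\rho,4n)$ is tight.
\end{proof}

\begin{lemma}\label{lem:light}
Let $(G_n,\rho_n)$ and $(G'_n,\rho'_n)$ be deterministic graphs, indexed by an infinite set of integers $n$. Suppose that, rescaled as above, they converge to spaces $P$ and $P'$ satisfying the bounds of {\rm(B5)} on bounded sets, and that $\xi_n(G_n)$ is bounded. Let $f_n:G_n\to G'_n$ be $L$-regular with $\dgr(f_n(\rho_n),\rho'_n)\leq L$. Then a subsequence of $(f_n)$ converges to an $L$-Lipschitz map $F:P\to P'$ which is light on the open ball of radius $2$ around the root.
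\end{lemma}

\begin{proof}
Realize each of the two convergences in a common metric space. By the Arzel\`a--Ascoli argument, there is an $L$-Lipschitz map $F$ such that, along a subsequence, $f_n(v_n)\to F(x)$ whenever $v_n\to x$.

The sum of $1/b(v)$ over a ball of radius $L$ is at most $1$. So for every set of vertices $V\subset B(\rho_n,2n)$, regularity gives $\sum_{v\in V}1/b(v)\leq L\,\#f_n(V)$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\#V\leq\big(L\,\#f_n(V)\big)^{7/8}\big(n^4\xi_n\big)^{1/8}.
\end{equation}

Suppose that $F$ takes a constant value $y$ on a non-degenerate continuum $\mathcal C$ inside the open ball of radius $2$. For small $r$, apply \eqref{eq:holder} to the set of vertices at rescaled distance less than $r$ from $\mathcal C$. For large $n$, their images lie within rescaled distance $2Lr$ of $y$. In the limit, the open $r$-neighborhood $\mathcal C_r$ of $\mathcal C$ satisfies
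\[
\Vol(\mathcal C_r)\leq C\,\Vol(B(y,2Lr))^{7/8}\leq Cr^{3.4},
\]
where $C$ does not depend on $r$. On the other hand, $\mathcal C_r$ contains at least $c/r$ disjoint balls of radius $r/2$, so that $\Vol(\mathcal C_r)\geq c\,r^{3.1}$. The two bounds are incompatible as $r\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uipt}}

By (B4) and scaling, any fixed ball around the root of $\mathcal P$ can be coupled with a ball of a dilated Brownian sphere, with probability arbitrarily close to $1$. Theorem \ref{thm:sphere} therefore gives the following for two independent Brownian planes $\mathcal P$ and $\mathcal P'$. Almost surely, on the open ball of radius $2$ in $\mathcal P$, there is no light Lipschitz map into $\mathcal P'$, and the only light Lipschitz map into $\mathcal P$ is the inclusion.

Suppose that (i) fails. Then for some integer $L$, with probability $q>0$, there is an $L$-regular map $f:\mathbf T\to\mathbf T'$ with $\dgr(f(\rho),\rho')\leq L$. By Lemma \ref{lem:tight}, choose $A$ such that $\P(\xi_n>A)\leq q/2$ for all $n$. By Skorokhod's theorem, there are copies $(\mathbf T_n,\mathbf T'_n)$ of $(\mathbf T,\mathbf T')$ which, rescaled by $n$, converge almost surely to $(\mathcal P,\mathcal P')$. For each $n$, with probability at least $q/2$, such a map exists from $\mathbf T_n$ to $\mathbf T'_n$ and $\xi_n(\mathbf T_n)\leq A$. Hence, with probability at least $q/2$, this happens for infinitely many $n$. Lemma \ref{lem:light} then produces a light Lipschitz map from the open ball of radius $2$ in $\mathcal P$ into $\mathcal P'$, a contradiction.

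Suppose that (ii) fails. We may assume that $L$ is an integer. There are $q,\varepsilon>0$ and infinitely many $n$ for which, with probability at least $q$, some $f\in\mathcal R_L$ moves a vertex of $B(\rho,n)$ by at least $\varepsilon n$. Run the same argument with $\mathbf T'_n=\mathbf T_n$, using one realization of the convergence for both source and target. With positive probability we obtain a Lipschitz map $F:\mathcal P\to\mathcal P$ which is light on the open ball of radius $2$ and moves a point of the closed unit ball by at least $\varepsilon$. This is again a contradiction. \qed

\begin{remark}
For injective maps, \eqref{eq:holder} can be replaced by $\#V=\#f_n(V)$, and only the scaling limit is needed. For instance, consider any model of random maps with $n$ vertices which converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense, for the uniform measure on vertices. Then the smallest Lipschitz constant of a bijection between two independent samples tends to infinity in probability. Our proof gives no rate, because it uses the Lebesgue density theorem and compactness. For the same reason, we do not know whether the convergence in Theorem \ref{thm:uipt}(ii) holds almost surely.
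\end{remark}

\end{document}
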